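# Weakly Correlated Inputs and the Fourier Growth of Protocols

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a simulation theorem for protocols whose inputs are weakly correlated. Suppose the $i$-th bits of Alice and Bob have correlation $\rho z_i$, where $z\in\{\pm1\}^n$ is unknown and $\rho\le c/\log n$. We show that the transcript of any protocol with $d\le n$ bits can be sampled *exactly* by a decision tree that makes $O(\rho d)$ expected queries to $z$.

As a consequence, the XOR-fibre of a $d$-bit protocol has level-two Fourier weight $O(d\log^{3/2}n)$. This is optimal up to the logarithmic factor, and it settles the level-two case of a conjecture of Girish, Sinha, Tal, and Wu (FOCS 2023), whose bound was $O(d^{3/2}\log^3 n)$. We also obtain a lifting theorem for the gap-Hamming gadget, a near-tight lower bound for the XOR-lift of Forrelation, and a $\operatorname{polylog}n$ versus $n^{1-\epsilon}$ quantum–classical separation for XOR functions. The proof turns the online decision tree simulator of Ben-David, Blais, Göös, and Maystre (FOCS 2022) into a two-party protocol.

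## 1 Introduction

We study the following question of Girish, Sinha, Tal, and Wu [GSTW23].

**Conjecture 1.** *If $h$ is the XOR-fibre of a $d$-bit randomised protocol, then $L_{1,2}(h)\le d\cdot\operatorname{polylog}n$.*

Here is what the terms mean. Let $C(x,y)$ be the probability that a protocol accepts $x,y\in\{\pm1\}^n$, and let $x\odot y$ be the coordinatewise product. The *XOR-fibre* of the protocol and its *level-$k$ weight* are
$$h(z):=\mathbb E[\,C(x,y)\mid x\odot y=z\,],\qquad L_{1,k}(h):=\sum_{|S|=k}|\hat h(S)|,$$
where $x,y$ are uniform. A depth-$d$ decision tree has $L_{1,k}\le(d\cdot\operatorname{polylog}n)^{k/2}$ [Tal20, SSW23], and this fact underlies the optimal separations between quantum and randomised query complexity. The question in [GSTW23] is whether protocols obey the same bound. They proved this for $k=1$, and Conjecture 1 is the first open case.

**The obstacle.** An XOR-fibre need not resemble a shallow decision tree, since two bits of communication compute the parity of all of $z$. Noise destroys this particular example. We therefore ask: *Does noise turn every protocol into a decision tree?*

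### 1.1 A new simulation theorem

The answer is yes, at noise level $1/\log n$. Let $\mu_z^\rho$ be the distribution of $(X,Y)$ in which the pairs $(X_i,Y_i)$ are independent and
$$\Pr[(X_i,Y_i)=(x,y)]=\tfrac14(1+\rho z_ixy).$$

**Theorem 1.** *Let $\Pi$ be a $d$-bit private-coin protocol on $\{\pm1\}^n\times\{\pm1\}^n$, and let $0<\rho\le 1/(2000\ln(d+4n))$. There is a randomised decision tree $R$ such that for every $z\in\{\pm1\}^n$:*

1. *$R(z)$ has exactly the distribution of the transcript of $\Pi$ on $\mu^\rho_z$;*
2. *$R$ makes at most $1300\rho\,(I_z+1)$ expected queries on $z$, where $I_z\le d$ is the mutual information between the transcript and the inputs.*

Public coins are handled by applying the theorem to each fixing of the coins. The conjecture follows.

**Theorem 2.** *The XOR-fibre $h$ of a $d$-bit randomised protocol satisfies $L_{1,2}(h)\le O(d\log^{3/2}n)$.*

The dependence on $d$ is optimal for $d\le n$: the product of two majorities on $\Theta(d)$ disjoint bits has level-two weight $\Theta(d)$.

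### 1.2 Lifting and separations

Write $\mathrm R$ and $\mathrm R^{cc}$ for bounded-error randomised query and communication complexity. The *gap-Hamming* gadget $\mathrm{GH}_{m,\delta}$ maps $x,y\in\{\pm1\}^m$ to the sign of $\langle x,y\rangle$, under the promise $|\langle x,y\rangle|\ge\delta m$.

**Theorem 3.** *Let $\delta\le1/(4000\ln(6nm))$ and $m\ge2\ln(100n)/\delta^2$. Then $\mathrm R^{cc}(f\circ \mathrm{GH}_{m,\delta})\ge\Omega(\mathrm R(f)/\delta)$ for every partial boolean function $f$ on $n$ bits.*

One may take $m=\Theta(\log^3n)$ and $\delta=\Theta(1/\log n)$. The composed function depends only on $x\odot y$, that is, it is an *XOR function*. Query separations therefore transfer to XOR functions.

**Corollary 4.** *For every $\epsilon>0$ there is a partial XOR function on $n$ bits with quantum communication complexity $O(\log^3 n)$ and randomised communication complexity $\Omega(n^{1-\epsilon})$.*

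Finally, let $n=2M$ with $M$ a power of two, and let $H$ be the orthogonal $M\times M$ Hadamard matrix. For $z=(z^1,z^2)$ put $\operatorname{forr}(z):=\langle z^1,Hz^2\rangle/M$. The problem $\mathrm{Forr}_\eta$ is to distinguish $\operatorname{forr}(z)\ge\eta/2$ from $|\operatorname{forr}(z)|\le\eta/10$.

**Theorem 5.** *For some $\eta=\Theta(1/\log^2n)$, computing $\mathrm{Forr}_\eta(x\odot y)$ requires $\Omega(\sqrt n)$ bits of randomised communication.*

Sampling $O(\sqrt n/\eta)$ entries solves this problem, so the bound is tight up to logarithmic factors. By contrast, the simultaneous quantum protocol of [GRT22], which uses entanglement, solves it with $\operatorname{polylog}n$ qubits after repetition.

### 1.3 Comparison with previous work

The best bounds we know of are listed below. The earlier Forrelation bounds use a slightly different inverse-logarithmic promise.

| | $L_{1,2}(h)$ | XOR-lift of Forrelation |
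|---|---|---|
| Girish, Raz, and Tal [GRT22] | $O(d^2)$ | $\tilde\Omega(n^{1/4})$ |
| Girish, Sinha, Tal, and Wu [GSTW23] | $O(d^{3/2}\log^3n)$ | $\tilde\Omega(n^{1/3})$ |
| This paper | $O(d\log^{3/2}n)$ | $\Omega(\sqrt n)$ |

It was observed in [GSTW23] that a randomised lifting theorem with a constant-size gadget would give better Fourier bounds. We do not prove such a theorem. Theorem 1 is a substitute that suffices at level two.

The general randomised lifting theorems of [GPW20, CFK+21, MM22] use gadgets of discrepancy $n^{-\Omega(1)}$. They do not cover Theorem 3 for $\delta=\Theta(1/\log n)$, where comparing one random coordinate already gives bias $\delta$. Separations as large as that of Corollary 4 were known via the inner-product gadget [BS21, SSW23], but those functions are not XOR functions.

Hadar, Liu, Polyanskiy, and Shayevitz [HLPS19] bound the information that a protocol gains about the correlation of its inputs. Theorem 1 instead reproduces the whole transcript, with a separate unknown sign in each coordinate. Other recent work on composition includes influence-based bounds for communication [Saw26] and a query composition theorem with a logarithmic loss [PP26].

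### 1.4 Techniques

**The starting point.** Ben-David, Blais, Göös, and Maystre [BBGM22] prove their composition theorem with an *online simulator*. It answers queries according to one of two distributions without knowing which. It may press a button to find out, and it does so with probability equal to the total variation distance between the two transcripts. If that distance is *linear* in the cost spent on a block, then the presses add up over the blocks by linearity of expectation. A related coupling appears in cryptography [MPR07].

**Two players.** We eliminate one pair $(X_k,Y_k)$ at a time. Fix the other inputs, and let $\alpha$ and $\beta$ be the biases that the players' messages reveal about $X_k$ and $Y_k$. The bit $z_k$ multiplies the probability of a transcript by $1+\rho z_k\alpha\beta$, while the information spent on the pair is about $\alpha^2+\beta^2$. So the effect of $z_k$ is linear in the cost, as required.

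The difficulty is that the simulator must itself be a protocol, since otherwise we cannot eliminate the next pair. Only Alice knows $\alpha$ and only Bob knows $\beta$. We therefore split $\alpha\beta$ into a telescoping sum over scales. Each term is a difference between two pairs of nearby strategies. The players each run the simulator of [BBGM22] on their own two strategies, and they share one button.

**Paying for the presses.** A press is a new message, and it can reveal about $\log n$ bits about the remaining pairs. However, a unit of information causes only $O(\rho)$ presses. For $\rho\le c/\log n$, each elimination thus removes more information than it adds. The bookkeeping is the chain rule, as in direct sum theorems [BBCR13].

### 1.5 Open questions

We do not settle the question of [GSTW23] at levels $k\ge3$. Our method would need higher moments of the number of queries, and we control only its expectation.

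**Open Problem 1.** Can the tree in Theorem 1 be made to have exponential tails on its number of queries?

**Open Problem 2.** Does Theorem 1 hold for some constant $\rho>0$?

## 2 Preliminaries

Entropy and information are measured in nats, and $u_+:=\max\{u,0\}$. We make no attempt to optimise constants.

### 2.1 Hybrid protocols

Fix $n$ and $\rho$. A *$k$-hybrid protocol* is a finite rooted tree with three kinds of internal nodes.

- At an *Alice node*, a child is drawn from a distribution that depends on $x\in\{\pm1\}^k$.
- At a *Bob node*, a child is drawn from a distribution that depends on $y\in\{\pm1\}^k$.
- At a *query node*, labelled by some $j\in[n]$, the child is determined by $z_j$.

A public coin is an Alice node whose distribution ignores $x$. We may let the players keep private memory. This adds no power, because a player can instead draw each message from its conditional distribution given their input and the transcript so far.

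Given $z$, we run the protocol on the first $k$ pairs of $\mu_z^\rho$. The *transcript* $\tau$ is the leaf reached. We write $\operatorname{cost}(\Pi,z)$ for the expected number of query nodes visited, and
$$\operatorname{info}(\Pi,z):=I(\tau;X_{\le k}Y_{\le k}).$$
An ordinary protocol is $n$-hybrid, and a $0$-hybrid protocol is a randomised decision tree.

### 2.2 Strategies and martingales

A *strategy* for Alice is a function $A\ge0$ on the nodes with $A(\text{root})=1$ such that

- $A(v)=\sum_wA(w)$ at each Alice node $v$, where $w$ ranges over the children of $v$;
- $A(w)=A(v)$ for every child $w$ of any other node $v$.

To *play* $A$ is to move from $v$ to $w$ with probability $A(w)/A(v)$. Each input $x$ defines a strategy $A_x$, namely the product of Alice's transition probabilities along the path. Strategies for Bob are defined in the same way.

If Alice plays $A$ and Bob plays $B$, then $v$ is reached with probability $A(v)B(v)Z(v)$. Here $Z(v)\in\{0,1\}$ indicates whether the query answers on the path to $v$ agree with $z$.

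An *$A$-martingale* is a real function $\alpha$ on the nodes with $A>0$ such that $\alpha(\text{root})=0$, $A(v)\alpha(v)=\sum_wA(w)\alpha(w)$ at Alice nodes, and $\alpha$ does not change at other nodes. Two facts are immediate.

- If $|\alpha|\le r$, then $A\cdot(1+\alpha/r)$ and $A\cdot(1-\alpha/r)$ are strategies.
- If Alice plays $A$, then $\mathbb E[\alpha(\tau)]=0$ for every strategy of Bob and every $z$.

# Part I: Simulation Theorem

In this part we prove Theorem 1. Section 3 gives two tools that concern a single player. Section 4 combines them to eliminate one input pair, and then iterates.

## 3 Two tools for one player

### 3.1 Online simulation

The first tool is the simulator of [BBGM22], stated for strategies. We include its short proof.

**Lemma 6.** *Let $A_0,A_1$ be strategies for Alice, and suppose she can learn a hidden bit $b$ by pressing a button at any of her nodes. She has a procedure with the following property for every node $v$, when the other moves on the path to $v$ are held fixed. Her moves follow this path with probability $A_b(v)$. They follow it without any press with probability $\min\{A_0(v),A_1(v)\}$.*

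*Proof.* Put $m:=\min\{A_0,A_1\}$. At an Alice node $v$, let $m':=\sum_wm(w)$, and note that $m'\le m(v)$.

If Alice has not yet pressed, she moves to $w$ with probability $m(w)/m(v)$, and she presses with the remaining probability $1-m'/m(v)$. Once she has pressed, at $v$ or earlier, she moves to $w$ with probability proportional to $A_b(w)-m(w)$.

Assume the claim for $v$. Then she reaches $w$ without a press with probability $m(w)$. The probability that she is at $v$ and has pressed, at $v$ or earlier, is
$$A_b(v)-m'=\sum_w\big(A_b(w)-m(w)\big).$$
So she reaches $w$ after a press with probability $A_b(w)-m(w)$. The lemma follows by induction. ∎

### 3.2 Truncation

The second tool makes a martingale bounded. It uses no knowledge of Bob's strategy or of $z$.

**Lemma 7.** *For every $A$-martingale $\alpha$ and $r>0$ there is an $A$-martingale $\gamma$ with $|\gamma|\le r$ such that, whenever Alice plays $A$,*
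$$\mathbb E|\alpha(\tau)-\gamma(\tau)|\le2\,\mathbb E\big(|\alpha(\tau)|-r\big)_+ .$$

*Proof.* We first truncate from above. Let $u:=(r-\alpha)_+$. At an Alice node let $\bar u(v):=\sum_w\frac{A(w)}{A(v)}u(w)$. By convexity, $\bar u(v)\ge u(v)$. Define $m(\text{root}):=r$, and at Alice nodes put
$$m(w):=m(v)\,u(w)/\bar u(v),$$
with $m(w):=0$ if $\bar u(v)=0$. At other nodes $m$ is unchanged.

By induction, $0\le m\le u$. In particular $m(v)=0$ whenever $\bar u(v)=0$, so $\alpha^\downarrow:=r-m$ is an $A$-martingale. It satisfies
$$\min\{\alpha,r\}\le\alpha^\downarrow\le r.$$
As $\alpha-\alpha^\downarrow$ has mean zero, we get $\mathbb E|\alpha-\alpha^\downarrow|=2\mathbb E(\alpha-\alpha^\downarrow)_+\le2\mathbb E(\alpha-r)_+$.

Now let $\gamma':=-(-\alpha)^\downarrow$. Then $-r\le\gamma'\le\max\{\alpha,-r\}$ and $\mathbb E|\alpha-\gamma'|\le2\mathbb E(-\alpha-r)_+$. Finally let $\gamma:=(\gamma')^\downarrow$. Then $|\gamma|\le r$ and
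$$\mathbb E|\gamma'-\gamma|\le2\mathbb E(\gamma'-r)_+\le2\mathbb E(\alpha-r)_+.$$
Adding the two error bounds proves the lemma. ∎

## 4 Eliminating an input pair

Theorem 1 follows by iterating the next lemma.

**Lemma 8.** *Let $1\le k\le n$, $N\ge4n$, and $\rho\le1/(2000\ln N)$. For every $k$-hybrid protocol $\Pi$ of depth at most $N$ there is a $(k-1)$-hybrid protocol $\Pi'$, deeper by at most $4$, with the following properties for every $z$.*

1. *A fixed function of the transcript of $\Pi'$ is distributed as the transcript of $\Pi$.*
2. *For some $G=G(z)\ge0$,*
$$\operatorname{cost}(\Pi',z)\le\operatorname{cost}(\Pi,z)+2\rho\,(160G+1/n),$$
$$\operatorname{info}(\Pi',z)\le\operatorname{info}(\Pi,z)-G/2+2/n.$$

*Proof of Theorem 1.* Put $N:=d+4n$ and apply Lemma 8 for $k=n,\dots,1$. All depths stay at most $N$. The result is a randomised decision tree that samples the transcript exactly.

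Fix $z$ and let $G_n,\dots,G_1$ be the numbers from the lemma. Information is nonnegative, so $0\le I_z-\frac12\sum_kG_k+2$. The expected number of queries is therefore at most
$$2\rho\Big(160\sum_kG_k+1\Big)\le\rho\,(640I_z+1282).\qquad∎$$

The rest of this section proves Lemma 8.

### 4.1 Construction

Let $U:=(X_{<k},Y_{<k})$ denote the inputs that remain. Given $x_{<k}$, let $A_+$ and $A_-$ be Alice's strategies in $\Pi$ for $x_k=+1$ and $x_k=-1$. Define
$$A:=\frac{A_++A_-}2,\qquad\alpha:=\frac{A_+-A_-}{A_++A_-}.$$
Then $\alpha$ is an $A$-martingale with $|\alpha|\le1$, and $A_{x_k}=A\cdot(1+x_k\alpha)$. Bob defines $B$ and $\beta$ from $y_{<k}$ in the same way.

Let $P_0(\ell):=A(\ell)B(\ell)Z(\ell)$, which is a distribution on the leaves for each value of $U$. Averaging over $(X_k,Y_k)$ shows that the transcript of $\Pi$ satisfies
$$\Pr[\tau=\ell\mid U]=P_0(\ell)\,W(\ell),\qquad W:=1+\rho z_k\alpha\beta.\tag{1}$$
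We write $\mathbb E_0$ for the expectation over $U$ and a leaf drawn from $P_0$.

**Scales.** Choose an integer $L\ge1$ with $4^{1-L}\le1/n$. For $0\le j\le L$ let
$$r_j:=2^{-j},\qquad p_j:=2\rho r_j^2 .$$
Note that $\sum_jp_j\le1$. Let $\alpha_0:=\alpha$ and $\alpha_{L+1}:=0$. For $1\le j\le L$, let $\alpha_j$ be the truncation of $\alpha$ at $r_j$ given by Lemma 7. Define $\beta_j$ likewise. Alice can compute every $\alpha_j$ from $x_{<k}$, and Bob can compute every $\beta_j$ from $y_{<k}$.

**The protocol $\Pi'$.**

1. A public coin picks $J=j$ with probability $p_j$, and $J=\bot$ with the remaining probability. If $J=\bot$, the players traverse $\Pi$ by playing $A$ and $B$, and then stop.
2. If $J=j$, Alice and Bob privately pick uniform signs $s$ and $t$. Define the hidden bit $b:=0$ if $st=z_k$, and $b:=1$ otherwise.
3. The players traverse $\Pi$. Each runs the procedure of Lemma 6, with independent coins, on their own pair of strategies
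$$A_c:=A\cdot\Big(1+\frac{s\,\alpha_{j+c}}{r_j}\Big),\qquad B_c:=B\cdot\Big(1+\frac{t\,\beta_{j+c}}{r_j}\Big)\qquad(c=0,1).$$
4. The first player to press sends, in place of a move, a special symbol that includes their sign. The other player replies with their sign, and $z_k$ is queried. Both now know $b$, and the traversal resumes at the same node. A later press by the other player needs no communication.

The functions $A_c,B_c$ are strategies because $\alpha_j,\alpha_{j+1},\beta_j,\beta_{j+1}$ are all bounded by $r_j$. The construction does not depend on $z$. Step 1 adds one edge to each path, and step 4 adds at most three.

### 4.2 Correctness

Let $\tau$ now denote the leaf of $\Pi$ at which the traversal ends. Given $U$, $J=j$, $s$, and $t$, Lemma 6 shows that $\tau=\ell$ with probability $A_b(\ell)B_b(\ell)Z(\ell)$.

We average over the signs. The two pairs with $st=z_k$ contribute $\frac12(1+z_k\alpha_j\beta_j/r_j^2)P_0$. The other two contribute $\frac12(1-z_k\alpha_{j+1}\beta_{j+1}/r_j^2)P_0$. Hence
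$$\Pr[\tau=\ell\mid U,J=j]=P_0(\ell)W_j(\ell),\qquad W_j:=1+z_k\,\frac{\alpha_j\beta_j-\alpha_{j+1}\beta_{j+1}}{2r_j^2}.\tag{2}$$
Averaging over $J$, the factor multiplying $P_0$ telescopes:
$$1+\sum_jp_j(W_j-1)=1+\rho z_k\sum_{j=0}^L(\alpha_j\beta_j-\alpha_{j+1}\beta_{j+1})=W.$$
By (1), the pair $(U,\tau)$ has the same distribution in $\Pi'$ as in $\Pi$. This proves the first item of Lemma 8.

### 4.3 Cost

Fix $z$. We take $G$ to be the information that $\Pi$ spends on the eliminated pair:
$$G:=I(\tau;X_kY_k\mid U).$$

**Claim 9.** $\mathbb E_0[\alpha^2+\beta^2]\le5G$.

*Proof.* Given $U$ and $\tau$, the pair $(X_k,Y_k)$ equals $(x,y)$ with probability $(1+\alpha x)(1+\beta y)(1+\rho z_kxy)/(4W)$. The conditional means of $X_k$ and $Y_k$ are therefore
$$m_X=\frac{\alpha+\rho z_k\beta}{W},\qquad m_Y=\frac{\beta+\rho z_k\alpha}W,$$
and $m_X^2+m_Y^2\ge(1-\rho)^2(\alpha^2+\beta^2)/W^2$.

Given $U$ alone, each of $X_k$ and $Y_k$ is uniform. Pinsker's inequality gives $G\ge I(\tau;X_k\mid U)\ge\mathbb E[m_X^2]/2$, and similarly for $m_Y$. Using (1), $W\le1+\rho$, and $\rho\le1/16$, we conclude that
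$$G\ge\frac14\,\mathbb E_0\big[W(m_X^2+m_Y^2)\big]\ge\frac{(1-\rho)^2}{4(1+\rho)}\,\mathbb E_0[\alpha^2+\beta^2]\ge\frac15\,\mathbb E_0[\alpha^2+\beta^2].\qquad∎$$

We measure the distance between the two strategies at scale $j$ by
$$e_j:=\frac1{r_j}\,\mathbb E_0\big[\,|\alpha_j-\alpha_{j+1}|+|\beta_j-\beta_{j+1}|\,\big],$$
and we put $\kappa:=\sum_jp_je_j$. The next claim says that this distance is linear in the information spent.

**Claim 10.** $\kappa\le\rho\,(160G+1/n)$.

*Proof.* For $j<L$, Lemma 7 and the triangle inequality give
$$\mathbb E_0|\alpha_j-\alpha_{j+1}|\le4\,\mathbb E_0(|\alpha|-r_j/2)_+.$$
Moreover, pointwise,
$$\sum_jr_j(|\alpha|-r_j/2)_+\le|\alpha|\sum_{j:\,r_j<2|\alpha|}r_j\le4\alpha^2 .$$
For $j=L$ we use $r_L|\alpha_L|\le r_L^2$. The same bounds hold for $\beta$. Hence
$$\kappa\le2\rho\big(16\,\mathbb E_0[\alpha^2+\beta^2]+2r_L^2\big).$$
Now apply Claim 9 and $4r_L^2\le1/n$. ∎

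Let $q$ be the probability that step 4 occurs. Given $U$, $J=j$, $s$, and $t$, Lemma 6 shows that Alice presses with probability
$$\sum_\ell\big(A_b-\min\{A_0,A_1\}\big)(\ell)\,B_b(\ell)Z(\ell)\le\frac2{r_j}\sum_\ell P_0(\ell)\,|\alpha_j(\ell)-\alpha_{j+1}(\ell)|,$$
where we used $B_b\le2B$. The same holds for Bob, so
$$q\le2\kappa.\tag{3}$$
The other queries of $\Pi'$ are those on the path to $\tau$, which has the same distribution as in $\Pi$. Thus $\operatorname{cost}(\Pi',z)=\operatorname{cost}(\Pi,z)+q$, and Claim 10 gives the cost bound of Lemma 8.

### 4.4 Information

For fixed $z$, the transcript of $\Pi'$ is determined by $\tau$, $J$, and a *record* $K$. The record is empty if step 4 does not occur. Otherwise it consists of $s$, $t$, and the depth in $\Pi$ of the node at which step 4 occurred. By the chain rule,
$$\operatorname{info}(\Pi',z)\le I(\tau;U)+I(J;U\mid\tau)+H(K).$$
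We bound the three terms in turn.

**The old transcript.** The pair $(U,\tau)$ is distributed as in $\Pi$, so $I(\tau;U)=\operatorname{info}(\Pi,z)-G$.

**The scale.** Since $J$ is independent of $U$, we have $I(J;U\mid\tau)\le I(J;U,\tau)=I(J;\tau\mid U)$. The last quantity is at most the expected divergence of the law of $\tau$ given $(U,J)$ from $P_0$. This divergence is zero when $J=\bot$. By (2), and using $\mathbb E_0W_j=1$ and $0\le W_j\le2$,
$$I(J;\tau\mid U)\le\sum_jp_j\,\mathbb E_0[W_j\ln W_j]\le\sum_jp_j\,\mathbb E_0(W_j-1)^2\le\sum_jp_j\,\mathbb E_0|W_j-1|.$$
Pointwise, $|W_j-1|\le(|\alpha_j-\alpha_{j+1}|+|\beta_j-\beta_{j+1}|)/(2r_j)$. So this term is at most $\kappa/2$.

**The record.** There are at most $4N$ nonempty records. Give each of them weight $1/(8Nn)$, and give the empty record weight $1-1/(2n)$. These weights sum to at most one. Entropy is at most cross-entropy, so by (3),
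$$H(K)\le q\ln(8Nn)+1/n\le2\kappa\ln(2N^2)+1/n.$$

As $N\ge4$, the last two terms sum to at most $6\kappa\ln N+1/n$. By Claim 10 and the bound on $\rho$,
$$6\kappa\ln N\le\tfrac{6}{2000}(160G+1/n)\le G/2+1/n.$$
Hence $\operatorname{info}(\Pi',z)\le\operatorname{info}(\Pi,z)-G/2+2/n$. This completes the proof of Lemma 8. ∎

# Part II: Applications

In this part we derive Theorem 2 (Section 5) and the communication lower bounds (Section 6). Both sections use the following observation. Under $\mu_z^\rho$, the coordinates of $X\odot Y$ are independent with means $\rho z_i$, and $X$ is uniform given $X\odot Y$.

## 5 Level-two weight

We need the level-two bound for decision trees [Tal20] in terms of *expected* cost. The proof below follows the martingale method of [GTW21].

**Lemma 11.** *Let $n\ge2$, and let $\varphi(z)$ be the acceptance probability of a randomised decision tree that makes at most $D$ expected queries on a uniform $z$. Then $L_{1,2}(\varphi)\le O(D\sqrt{\log n}+n^{-2})$.*

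*Proof of Theorem 2.* If $d>n$, then Cauchy–Schwarz and Parseval give $L_{1,2}(h)\le n\le d$. So assume $1\le d\le n$. Since $L_{1,2}$ is convex, we may also assume that the protocol is deterministic.

Let $\rho:=1/(2000\ln5n)$. The protocol accepts $\mu_z^\rho$ with probability
$$\varphi(z)=\sum_S\rho^{|S|}\hat h(S)\prod_{i\in S}z_i .$$
By Theorem 1, $\varphi$ is exactly the acceptance probability of a tree with expected cost $O(\rho d)$. Lemma 11 gives
$$\rho^2L_{1,2}(h)=L_{1,2}(\varphi)\le O(\rho d\sqrt{\log n}+n^{-2}).$$
Dividing by $\rho^2$ proves the theorem. ∎

*Proof of Lemma 11.* By convexity it suffices to treat a deterministic tree, and we may assume that it never repeats a query. Let $z$ be uniform, and let $i_1,\dots,i_Q$ be the coordinates queried. For $i\ne j$ let $\epsilon_{ij}\in\{\pm1\}$ be the sign of $\hat\varphi(\{i,j\})$, and put $\epsilon_{ii}:=0$. Define
$$\lambda_i(t):=\sum_{u\le\min\{t,Q\}}\epsilon_{i\,i_u}z_{i_u},\qquad F:=\sum_{t\le Q}z_{i_t}\,\lambda_{i_t}(t-1).$$
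Given the leaf, the unqueried bits are uniform and independent. Therefore
$$L_{1,2}(\varphi)=\mathbb E\Big[\varphi(z)\sum_{i<j}\epsilon_{ij}z_iz_j\Big]=\mathbb E[\varphi(z)F]\le\mathbb E|F|.$$

The partial sums of $F$ form a martingale that starts at zero. Davis's inequality [Dav70] states that, for such a martingale, $\mathbb E|F|\le O(\mathbb E V)$, where $V$ is the square root of the sum of the squared increments. Here
$$V^2=\sum_{t\le Q}\lambda_{i_t}(t-1)^2.$$
Each $\lambda_i$ is a martingale with increments bounded by $1$. By Azuma's inequality and a union bound, except with probability $2n^{-4}$ we have $|\lambda_i(t)|\le\sqrt{12t\ln n}$ for all $i,t\le n$. In that case $V\le Q\sqrt{12\ln n}$, and in every case $V\le n^{3/2}$. Hence $\mathbb EV\le\sqrt{12\ln n}\cdot\mathbb EQ+2n^{-5/2}$. ∎

## 6 Communication lower bounds

Suppose a $d$-bit protocol computes $f(z)$ from weakly correlated inputs with success probability at least $0.65$, and that Theorem 1 applies. Stop the resulting tree once it would exceed $20$ times the bound on its expected cost. By Markov's inequality it still succeeds with probability at least $0.6$. Error reduction then gives
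$$\mathrm R(f)\le O(\rho\,(d+1)).\tag{4}$$

### 6.1 Lifting with gap-Hamming

*Proof of Theorem 3.* We may assume that $f$ is not constant, so that $d:=\mathrm R^{cc}(f\circ\mathrm{GH}_{m,\delta})$ satisfies $1\le d\le nm+1$. Put $\rho:=2\delta$. Given $z\in\operatorname{Dom}(f)$, let $z'\in\{\pm1\}^{nm}$ repeat each bit of $z$ exactly $m$ times, and run the protocol on $\mu_{z'}^\rho$.

Let $X^i,Y^i$ be the $i$-th blocks. Then $z_i\langle X^i,Y^i\rangle$ is a sum of $m$ independent signs, each of mean $2\delta$. By Hoeffding's inequality, it is less than $\delta m$ with probability at most $e^{-\delta^2m/2}\le1/(100n)$. The protocol therefore outputs $f(z)$ with probability at least $2/3-1/100>0.65$.

Theorem 1 applies because $d+4nm\le6nm$, and a query to $z'$ is a query to $z$. Now (4) gives $d\ge\Omega(\mathrm R(f)/\delta)$. ∎

*Proof of Corollary 4.* For every $\epsilon>0$ there is a partial function $f$ on $n$ bits with quantum query complexity $O_\epsilon(1)$ and $\mathrm R(f)\ge\Omega(n^{1-\epsilon/2})$ [BS21, SSW23]. Compose it with $\mathrm{GH}_{m,\delta}$, where $m=\Theta(\log^3n)$ and $\delta=\Theta(1/\log n)$ satisfy the hypotheses of Theorem 3.

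The result is an XOR function on $nm$ bits with randomised complexity $\Omega(n^{1-\epsilon/2})\ge\Omega((nm)^{1-\epsilon})$. Each quantum query can be simulated with $O(m+\log n)$ qubits of communication [BCW98]. ∎

### 6.2 Forrelation

*Proof of Theorem 5.* Let $f$ be the problem of distinguishing $\operatorname{forr}(z)\ge3/5$ from $|\operatorname{forr}(z)|\le1/100$. Aaronson and Ambainis [AA18] proved that $\mathrm R(f)\ge\Omega(\sqrt n/\log n)$.

Put $\rho:=1/(2000\ln5n)$ and $\eta:=\rho^2$. Take a protocol for $\mathrm{Forr}_\eta(x\odot y)$ with $d\le n$ bits; if there is none, we are done. Run it on $\mu_z^\rho$, and write $w=(w^1,w^2):=X\odot Y$. Then $\mathbb E[\operatorname{forr}(w)]=\eta\operatorname{forr}(z)$. By the Efron–Stein inequality and the orthogonality of $H$,
$$\operatorname{Var}[\operatorname{forr}(w)]\le\frac{\mathbb E\|Hw^2\|^2+\mathbb E\|H^{\mathsf T}w^1\|^2}{M^2}=\frac2M.$$
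By Chebyshev's inequality, $|\operatorname{forr}(w)-\eta\operatorname{forr}(z)|\le\eta/20$ with probability $1-o(1)$. When this holds and $z\in\operatorname{Dom}(f)$, we have $\mathrm{Forr}_\eta(w)=f(z)$.

So for large $n$ the protocol outputs $f(z)$ with probability at least $0.65$. By (4), $d+1\ge\Omega(\mathrm R(f)/\rho)\ge\Omega(\sqrt n)$. ∎
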